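\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\ab}{\underline\alpha}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[2D MKG at null infinity]{Large data asymptotics at null infinity for the 2D Maxwell-Klein-Gordon and Yang-Mills equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic behavior near the light cone of solutions of the massless Maxwell-Klein-Gordon equation in 2D. The data are smooth and electrostatic outside a disc, with no restriction on size, charge or symmetry. Outside a closed null set of directions, $t^{1/2}$ times the solution agrees up to $O(t^{-1/2+\epsilon})$ with a unique solution of a nonlinear gauge theory in $1+1$ dimensions, whose time variable is $\log t$. As a consequence, neutral solutions decay at the linear rate and radiate no charge in almost every direction. For charged solutions the energy near the cone can grow like $\log t$. The proof works for every compact gauge group, so it also covers the Yang-Mills equation.
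\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper is about the long time behavior of the Maxwell-Klein-Gordon equation (MKG) in two space dimensions. Much is known about the Cauchy problem. Moncrief \cite{M} proved that smooth solutions are global, and Ginibre and Velo \cite{GV} did the same for the non-abelian system. Czubak and Pikula \cite{CP} obtained local well-posedness in the Coulomb gauge for data with more than half a derivative in $L^2$, and Pecher \cite{P} enlarged their range of exponents. These results do not describe the solution as $t\to\infty$. We know of no such description, even for small data.

In 3D the question has been answered for localized data. Lindblad and Sterbenz \cite{LS} proved decay for small data, and Candy, Kauffman and Lindblad \cite{CKL} showed that near the light cone the scalar field is a free wave with an explicit logarithmic phase. Decay for large data with arbitrary charge is due to Yang and Yu \cite{YY}; see also Wei, Yang and Yu \cite{WYY}.

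There are three additional obstacles in 2D. First, free waves decay only like $t^{-1/2}$. The cubic terms therefore act as potentials of size $1/t$, and they cannot be neglected for any size of the data. Second, the equation is subconformal, and weighted energy estimates lose too much. For the defocusing model $\Box\phi=|\phi|^{p-1}\phi$, Wei and Yang \cite{WY} obtain the rate $t^{-1/2}$ when $p>11/3$. For $p=3$, which has the scaling of MKG, their rate is $t^{-1/4+\epsilon}$. (See \cite{WY2} for Chern-Simons-Higgs, and \cite{Yu} for a small data quasilinear problem in 2D with long range effects.) Third, a charged solution has infinite energy, and its Coulomb field feeds energy into the light cone at the nonintegrable rate $1/t$.

We show that the solution nevertheless has precise asymptotics in almost every null direction. They are governed by the asymptotic system, in the sense of H\"ormander \cite{H} and Lindblad and Rodnianski \cite{LR}, which here is a full gauge theory in $1+1$ dimensions.

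The proof follows the scheme of partial regularity \cite{CKN}, carried out at null infinity. After time $t$, a signal that stays at bounded distance from the light cone can turn by an angle of at most $O(t^{-1/2})$. A maximal inequality controls the energy in sectors of this width around almost every direction. The main step is to show that this control forces the solution to become independent of the angle across the sector. A stability argument then gives smoothness in a fixed neighborhood of the direction. We work on null hyperplanes, which were also used in \cite{WY}, and in the light-front gauge of the physics literature \cite{KS}.

\subsection{The system and the main results}

Let $G$ be a compact Lie group, with an invariant inner product on its Lie algebra $\g$. Let $V$ be a finite dimensional real orthogonal representation. We write $\xi\cdot\phi$ for the action of $\g$ on any representation, so that $\xi\cdot\zeta=[\xi,\zeta]$ on $\g$. Define the antisymmetric bilinear map $j$, with values in $\g$, by
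\[
\ip{j(\phi,\chi),\xi}=\ip{\xi\cdot\phi,\chi}.
\]
For a $\g$-valued $1$-form $A$, let $D_\mu=\p_\mu+A_\mu\cdot{}$ and $F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu+[A_\mu,A_\nu]$. On $\R^{2+1}$ with the metric $-dt^2+dx^2$ we consider
\begin{equation}\label{mkg}
D^\mu D_\mu\phi=0,\qquad D_\mu F^{\mu\nu}=j(\phi,D^\nu\phi).
\end{equation}
MKG is the case $\g=\R$, $V=\mathbb C$, $\xi\cdot\phi=i\xi\phi$, where $j(\phi,\chi)=\Im(\bar\phi\chi)$. The Yang-Mills equation is the case $V=\{0\}$.

We pose data at $t=1$. They are called \emph{admissible} if they are smooth, satisfy the Gauss constraint, and for some $r_0<1$ satisfy
\[
\phi=D_t\phi=0,\qquad A_k=0,\qquad F_{k0}=\p_kh\qquad (k=1,2,\ |x|>r_0).
\]
Here $h$ is harmonic, takes values in an abelian subalgebra of $\g$, and $\nabla h\to0$ at infinity. Thus
\begin{equation}\label{h}
h=\frac{Q}{2\pi}\log|x|+h_0\big(x/|x|^2\big),
\end{equation}
with $h_0$ harmonic in the disc of radius $1/r_0$. The element $Q\in\g$ is the total charge. The condition $r_0<1$ is only a normalization, by scaling and time translation. For MKG this class contains all $C_c^\infty$ Coulomb gauge data for $(A_1,A_2,\phi)$ as in \cite{CP}, with $A_0$ of at most logarithmic growth. Admissible data have a global smooth solution, which is unique up to gauge and has finite speed of propagation \cite{GV}.

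To state the results we use the coordinates
\begin{equation}\label{coord}
e^s=\frac{t+x_1}2,\qquad u=\frac{t^2-|x|^2}{t+x_1},\qquad z=\frac{2x_2}{t+x_1}
\end{equation}
in the region $s,u\ge0$. Letting $s\to\infty$ with $(u,z)$ fixed means following a light ray in the direction $\theta$ given by $z=2\tan(\theta/2)$. Along it, $s=\log t+O(1)$ and $(1+z^2/4)(t-|x|)\to u$. We impose the gauge
\begin{equation}\label{gauge}
A_u=0,\qquad A_s|_{u=0}=0,\qquad A_z|_{s=u=0}=0,
\end{equation}
by a gauge transformation equal to the identity at $s=u=z=0$. Set
\[
\Phi=e^{s/2}\phi,\qquad a=e^{-s/2}A_z,\qquad \psi=(\Phi,a)\in V\oplus\g,\qquad b=A_s.
\]
For free waves, $\psi$ converges as $s\to\infty$ to the radiation field of Friedlander \cite{Fr}. For \eqref{mkg} the asymptotic system is
\begin{subequations}\label{as}
\begin{gather}
2(\p_s+b\cdot{})\p_u\psi+R\cdot\psi+\nabla\mathcal V(\psi)=0,\qquad \mathcal V(\psi)=\tfrac12|a\cdot\Phi|^2,\label{as1}\\
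\p_ub=R,\qquad \p_uR=j(\psi,\p_u\psi),\label{as2}\\
(\psi,b,R)|_{u=0}=(0,0,q).\label{as3}
\end{gather}
\end{subequations}
The direction enters only through the constant
\[
q=q(z)=-\frac{Q}{2\pi(1+z^2/4)}.
\]
For MKG, \eqref{as1} reads
\[
2(\p_s+ib)\p_u\Phi+iR\Phi+a^2\Phi=0,\qquad 2\p_s\p_ua+|\Phi|^2a=0.
\]
So \eqref{as} is MKG in $1+1$ dimensions, written in null coordinates and coupled to a neutral scalar $a$.

We call a quantity \emph{tame} on a set of $(u,z)$ if, uniformly on that set, it is $O(e^{\epsilon s})$ as $s\to\infty$ for every $\epsilon>0$.

\begin{thm}\label{main}
Let $(A,\phi)$ solve \eqref{mkg} with admissible data, and let $U>0$. There is a closed set $\Sigma_U\subset\R$ of Lebesgue measure zero such that the following hold for every $z_0\notin\Sigma_U$.
\begin{itemize}
\item \textbf{(Regularity)} For some open interval $J\ni z_0$, all derivatives of $\psi$ and $b$ in $(s,u,z)$ are tame on $[0,U]\times J$.
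\item \textbf{(Asymptotics)} There is a smooth solution $(\psi_\infty,b_\infty)$ of \eqref{as} with $q=q(z_0)$, defined on some $[s_0,\infty)\times[0,U]$, such that at $z=z_0$
\[
|\p_{s,u}^k(\psi-\psi_\infty)|+|\p^k_{s,u}(b-b_\infty)|\le C_{k,\epsilon}\,e^{-(\frac12-\epsilon)s}
\qquad\text{for all }k\ge0,\ \epsilon>0.
\]
\item \textbf{(Uniqueness)} If $\tilde\psi$ solves \eqref{as} with the same $q$, and $\norm{\tilde\psi(s)-\psi(s,\cdot,z_0)}_{H^1(0,U)}=O(e^{-cs})$ for some $c>0$, then $\tilde\psi=\psi_\infty$ for large $s$.
\end{itemize}
\end{thm}

Up to factors depending only on $z$, the integrals of $j(\psi,\p_u\psi)$ and $|\p_u\psi|^2$ over $[0,u]$ measure the charge and the energy per unit angle lying ahead of the retarded time $u$. The next statement describes them.

\begin{cor}\label{cor}
Let $z_0\notin\Sigma_U$ and let $J$ be as above.
\begin{itemize}
\item \textbf{(Decay)} For $(u,z)\in[0,U]\times J$ and large $t$ we have $|\phi|\lesssim t^{-1/2}(\log t)^{1/2}$. If $Q=0$, then $|\phi|\lesssim t^{-1/2}$.
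\item \textbf{(No charged radiation)} If $Q=0$, then at $z=z_0$
\[
\sup_{0\le u\le U}\Big(\Big|\int_0^uj(\psi,\p_u\psi)\,du'\Big|+|a\cdot\Phi|\Big)=o(s^{-1/4}).
\]
The family $\psi(s,\cdot,z_0)$ is bounded in $H^1(0,U)$, and each of its limit points in $C([0,U])$ as $s\to\infty$ satisfies
\begin{equation}\label{neutral}
j(\psi,\p_u\psi)=0,\qquad a\cdot\Phi=0.
\end{equation}
\item \textbf{(Energy growth)} For any $Q$ and all but countably many $u\in(0,U)$, the limit
\[
\sigma(u)=\lim_{s\to\infty}\frac1s\int_0^u|\p_u\psi(s,u',z_0)|^2du'
\]
exists, and $0\le\sigma(u)\le\frac12|q(z_0)|^2$.
\end{itemize}
\end{cor}

Our last result shows that the nonlinear system \eqref{as} is needed however small the data are. Consider admissible data with a common $r_0$, which depend smoothly on $\lambda\in[0,1]$ and vanish at $\lambda=0$. By the Gauss constraint the charge is $O(\lambda^2)$, so $q_*=\lim_{\lambda\to0}\lambda^{-2}q^\lambda(z_0)$ exists. The derivative of the solution at $\lambda=0$ is a free wave. Let $\psi_+(u)$ be its radiation field at $z_0$.

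\begin{thm}\label{small}
Fix $U$ and $z_0$. For small $\lambda$ the conclusions of Theorem \ref{main} and Corollary \ref{cor} hold at $z_0$. For every $\tau>0$,
\[
\lambda^{-1}\psi^\lambda(\tau/\lambda^2,\cdot,z_0)\to\psi_*(\tau)\quad\text{in }H^1(0,U)\text{ as }\lambda\to0,
\]
where $\psi_*$ solves \eqref{as} with $q=q_*$ and $\psi_*(0)=\psi_+$. Suppose also that $R_+=q_*+\int_0^uj(\psi_+,\p_u\psi_+)\,du'$ satisfies
\begin{equation}\label{screen}
\int_0^U\big(|R_+|^2+|a_+\cdot\Phi_+|^2\big)\,du<|q_*|^2U.
\end{equation}
Then $\sigma$ does not vanish identically on $(0,U)$ when $\lambda>0$ is small.
\end{thm}

\begin{remark}
Condition \eqref{neutral} is a classical form of confinement. For MKG it says that $\Phi$ has constant phase, and $a=0$, on each interval where $\Phi\ne0$. For Yang-Mills it says $[a,\p_ua]=0$. Free waves obey no such restriction. If $q_*=0$ and $\psi_+$ violates \eqref{neutral}, then $\psi_*$ is not stationary. The solution then leaves the linear radiation field by a fixed relative amount when $\log t\simeq\lambda^{-2}$.
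\end{remark}

\begin{remark}
For MKG, \eqref{screen} holds for all radial data with $q_*\neq0$ and no magnetic field, once $U$ is large. See Remark \ref{radial}. So the logarithmic growth in Corollary \ref{cor} does occur.
\end{remark}

\begin{remark}
We do not know whether $\Sigma_U$ can be nonempty, or whether the limit point in Corollary \ref{cor} is unique up to gauge. Our results concern bounded $t-|x|$ and say nothing about the interior of the light cone.
\end{remark}

Section \ref{prelim} rewrites the equations and collects the basic inequalities. Section \ref{sas} treats the asymptotic system. Theorem \ref{main} is proved in Section \ref{proof}, and the other two results in Section \ref{rest}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
The symbol $\lesssim$ hides a positive constant, and $\simeq$ means $\lesssim$ in both directions. All constants may depend on $G$ and $V$. We put
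\[
\kappa=e^{-s/2},\qquad \p_y=\kappa\p_z,\qquad D_y=\kappa D_z=\p_y+a\cdot{},\qquad Iw(u)=\int_0^uw(u')\,du'.
\]
The derivative $\p_s$ is always taken at fixed $z$. The curvature components are
\[
R=F_{us},\qquad \ab=\kappa F_{uz},\qquad \alpha=\kappa F_{sz},
\]
so that
\begin{equation}\label{comm}
[D_u,D_s]=R\cdot{},\qquad [D_u,D_y]=\ab\cdot{},\qquad [D_s,D_y]=\alpha\cdot{}-\tfrac12D_y.
\end{equation}

\subsection{The equations in null coordinates}
Inverting \eqref{coord} gives
\[
t=e^s(1+z^2/4)+u/2,\qquad x_1=e^s(1-z^2/4)-u/2,\qquad x_2=e^sz.
\]
The metric is $-2e^s\,ds\,du+e^{2s}dz^2$, and \eqref{mkg} becomes
\begin{align*}
(D_sD_u+D_uD_s)\Phi&=D_y^2\Phi, & (D_s-\tfrac12)\ab+D_u\alpha&=-j(\Phi,D_y\Phi),\\
D_uR&=D_y\ab+j(\Phi,D_u\Phi), & -D_sR&=D_y\alpha+j(\Phi,D_s\Phi).
\end{align*}
The Bianchi identity is $(D_s+\frac12)\ab-D_u\alpha=D_yR$. We group the fields as
\[
X=(D_u\Phi,\ab),\qquad Y=(D_y\Phi,R),\qquad \tilde Y=(D_y\Phi,-R),\qquad Z=(D_s\Phi,\alpha),
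\]
and introduce the symmetric operator $B_\Phi(\chi,\xi)=(\xi\cdot\Phi,\,j(\Phi,\chi))$ on $V\oplus\g$. Using \eqref{comm}, we obtain
\begin{align}
2D_sX&=D_yY-B_\Phi Y, & D_uY&=D_yX+B_\Phi X,\label{XY}\\
2D_uZ&=D_y\tilde Y-B_\Phi\tilde Y+(0,\ab), & D_s\tilde Y&=D_yZ+B_\Phi Z-\tfrac12(D_y\Phi,0).\label{ZY}
\end{align}
The terms with $B_\Phi$ cancel in the energy identities
\begin{align}
\p_s|X|^2+\tfrac12\p_u|Y|^2&=\p_y\ip{X,Y},\label{I1}\\
\tfrac12\p_s|Y|^2+\p_u|Z|^2&=\p_y\ip{Z,\tilde Y}+\ip{\alpha,\ab}-\tfrac12|D_y\Phi|^2.\label{I2}
\end{align}

Let $M_\psi=a\cdot{}+B_\Phi$. This operator is linear in $\psi$, and $M_\psi^*=-a\cdot{}+B_\Phi$. In the gauge \eqref{gauge}, the system \eqref{XY} takes the closed form
\begin{equation}\label{sys}
2(\p_s+b\cdot{})X=\p_yY-M_\psi^*Y,\qquad \p_uY=\p_yX+M_\psi X,\qquad \p_u\psi=X,\qquad \p_ub=R.
\end{equation}

Next we compute the boundary values on $u=0$. Near this cone the solution is gauge equivalent to $\phi=0$, $A=h\,dt$, by finite speed of propagation. So $F=dh\wedge dt$ there. On $u=0$ the transformation to \eqref{gauge} takes values in an abelian subgroup and does not change $F$. We find
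\[
R=-\tfrac12\big(|x|\p_1h+x\cdot\nabla h\big),\qquad F_{sz}=\p_sh\,\p_zt-\p_zh\,\p_st\qquad\text{on }u=0.
\]
The logarithm in \eqref{h} contributes $q(z)$ to $R$. It contributes nothing to $F_{sz}$, because $|x|=t$. The contributions of $h_0$ to $e^sR$ and to $F_{sz}$ are smooth functions of $(e^{-s},z)\in[0,1]\times\R$. Also $A_z=\int_0^sF_{sz}\,ds'$. Hence, with $Y_q=(0,q)$ and locally uniformly in $z$,
\begin{equation}\label{bdry}
b=0,\qquad |\p^k_{s,z}(\psi,\ Z,\ Y-Y_q)|\le C_k(1+s)\kappa\qquad\text{on }u=0.
\end{equation}

\subsection{Function spaces}\label{spaces}
Given $U$ and $z_0$, let $y=(z-z_0)/\kappa$ and
\[
K_U=\{(u,y):\ 0\le u\le U,\ |y|\le U+2-u\}.
\]
We write $|w|_p$ for the norm of $w(s,u,\cdot)$ in $L^p_y$ over the section $|y|\le U+2-u$. Mixed norms such as $L^2_sL^\infty_uL^2_y$ use these sections, and are taken from right to left. We also use the weighted norms $\norm{w}_\gamma=\norm{e^{-\gamma u}w}_{L^2}$ for $\gamma\ge1$.

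\subsection{Basic estimates}
The sections have length at least one and shrink as $u$ increases. Therefore
\begin{gather}
|w|_\infty^2\lesssim|w|_2^2+|w|_2\min\big(|\p_yw|_2,|D_yw|_2\big),\label{sob}\\
\sup_{u_0\le u\le u_1}|w|_2^2\le|w(u_0)|_2^2+2\int_{u_0}^{u_1}|w|_2|\p_uw|_2\,du.\label{trace}
\end{gather}
On any interval $[0,u_1]$, the inequalities of Young and Cauchy-Schwarz give
\begin{equation}\label{volt}
\norm{Iw}_\gamma\le\gamma^{-1}\norm{w}_\gamma,\qquad \sup_u e^{-\gamma u}|Iw|\le\gamma^{-1/2}\norm{w}_\gamma.
\end{equation}

\begin{lem}\label{flux}
Suppose $\p_se_1+\p_ue_2=\p_ye_3+e_4$, where $e_1,e_2\ge0$ and $|e_3|\le\frac12e_1+e_2$. Integrate over $|z-z_0|\le\varrho(s,u)$. Then
\[
\p_s\int e_1\,dz+\p_u\int e_2\,dz-\int e_4\,dz
\]
is nonpositive if $\varrho_s\le-\kappa/2$ and $\varrho_u\le-\kappa$. It is nonnegative if $\varrho_s\ge\kappa/2$ and $\varrho_u\ge\kappa$.
\end{lem}
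\begin{proof}
The expression is the sum of $\varrho_se_1+\varrho_ue_2\pm\kappa e_3$ over the two endpoints.
\end{proof}

The first case covers $\varrho=d+(L-u)\kappa$ for $d\ge0$ and $u\le L-1$. In particular it covers $K_U$. The lemma applies to \eqref{I1} and \eqref{I2}. It also applies to solutions of
\begin{equation}\label{lin}
2D_sX'=D_yY'-B_\Phi Y'+f,\qquad D_uY'=D_yX'+B_\Phi X'+g,
\end{equation}
which satisfy \eqref{I1} with the extra term $\ip{X',f}+\ip{Y',g}$ on the right.

\section{The asymptotic system}\label{sas}

In this section $\norm{\cdot}$ is the norm of $L^2(0,U)$. Constants may depend on upper bounds for $U$ and $|q|$.

\subsection{Reduction to an ODE}
For $X\in L^2(0,U)$, put $\psi=(\Phi,a)=IX$ and
\begin{gather*}
R[X]=q+Ij(\psi,X),\qquad b[X]=IR[X],\qquad Y[X]=(a\cdot\Phi,R[X])=Y_q+I(M_\psi X),\\
\F_q(X)=-b[X]\cdot X-\tfrac12M_\psi^*Y[X].
\end{gather*}
We have $M_\psi^*Y[X]=R[X]\cdot\psi+\nabla\mathcal V(\psi)$. So \eqref{as} is the ODE $\p_sX=\F_q(X)$, and $\F_q$ is a continuous cubic polynomial on $L^2$ and on each $H^k$. Define also
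\[
P[X](u)=\tfrac12\int_0^u|Y[X]|^2du',\qquad Z[X]=I\F_q(X)+b[X]\cdot\psi.
\]
The next lemma is the conservation of energy and momentum in null coordinates, as used for scalar equations in \cite{LT}.

\begin{lem}\label{cons}
If $\p_sX=\F_q(X)+r$, then for $0\le u\le U$
\begin{align}
\p_s\int_0^u|X|^2du'&=\tfrac12|q|^2-\tfrac12|Y[X](u)|^2+O(\norm X\norm r),\label{c1}\\
\p_sP[X](u)&=-|Z[X](u)|^2+O\big((1+\norm X)^3\norm r\big).\label{c2}
\end{align}
\end{lem}
\begin{proof}
By the chain rule and density, we may assume that $r=0$ and $X$ is smooth. We drop the brackets. Then $2\ip{X,\F_q(X)}=-\ip{M_\psi X,Y}=-\frac12\p_u|Y|^2$, which gives \eqref{c1}.

Next, $Z=D_s\psi$, and
\[
2D_sX=-R\cdot\psi-\nabla\mathcal V,\qquad 2\p_uZ=R\cdot\psi-\nabla\mathcal V.
\]
Since $j$ is antisymmetric and $\mathcal V$ is invariant,
\[
\p_u\big(D_sR+j(\psi,Z)\big)=j(\psi,D_sX+\p_uZ)=-j(\psi,\nabla\mathcal V)=0.
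\]
The expression in parentheses vanishes at $u=0$, so $D_sR=-j(\psi,Z)$. Hence
\[
\p_u|Z|^2=\ip{R,j(\psi,Z)}-\p_s\mathcal V=-\tfrac12\p_s|Y|^2,
\]
and \eqref{c2} follows.
\end{proof}

By \eqref{c1}, solutions of \eqref{as} are global forward in time.

Now let $X$ come from the 2D solution, with $z$ fixed and $q=q(z)$. By \eqref{sys},
\begin{equation}\label{res}
\begin{split}
Y-Y[X]&=(Y|_{u=0}-Y_q)+I\p_yX+I(M_{\psi|_{u=0}}X),\\
\p_sX-\F_q(X)&=\tfrac12\p_yY-I(R-R[X])\cdot X-\tfrac12M_\psi^*(Y-Y[X])-\tfrac12M^*_{\psi|_{u=0}}Y[X].
\end{split}
\end{equation}
Together with \eqref{bdry}, this gives
\begin{align}
\norm{Y-Y[X]}_{L^\infty}&\lesssim\norm{\p_yX}+(1+\norm X)(1+s)\kappa,\label{res1}\\
\norm{\p_sX-\F_q(X)}&\lesssim\norm{\p_yY}+(1+\norm X)^2\big(\norm{\p_yX}+(1+s)\kappa\big).\label{res2}
\end{align}

\subsection{Estimates for approximate solutions}

\begin{lem}\label{forced}
Let $\p_sX=\F_q(X)+r$ on an interval with left endpoint $S\ge1$. Suppose that
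\[
\norm{X(S)}^2+\norm{Y[X(S)]}^2\le\Lambda S,\qquad \int s^2\norm r\,ds\le1.
\]
Then, with $C$ depending only on $\Lambda$ and on upper bounds for $U$ and $|q|$,
\begin{equation}\label{fb}
\norm{X(s)}\le Cs^{1/2},\qquad \norm{Y[X(s)]}_{L^\infty}\le Cs^{3/4}.
\end{equation}
If the interval is $[S,\infty)$, then $P[X(s)]$ converges uniformly to a nondecreasing Lipschitz function $P_\infty$, and $\norm{IX(s)}_{L^\infty}^2=o(s)$.
\end{lem}
\begin{proof}
The bound for $X$ follows from \eqref{c1}. The error in \eqref{c2} is then integrable, so $\norm{Y[X]}^2\lesssim S$. Hence
\[
\norm{Y[X]}^2_{L^\infty}\le|q|^2+2\norm{Y[X]}\,\norm{M_{IX}X}\lesssim s^{3/2}.
\]

On $[S,\infty)$, \eqref{c2} shows that $P[X(s)](u)$ has a limit $P_\infty(u)$ for each $u$. By \eqref{c1}, $\int_S^s|Y[X](u)|^2ds'\lesssim s$ uniformly in $u$. Averaging in time, we see that $P_\infty$ is Lipschitz. Monotone functions that converge pointwise to a continuous function converge uniformly. So \eqref{c2} gives
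\[
\sup_u\int_{s_0}^\infty|Z[X](u)|^2ds\to0\qquad\text{as }s_0\to\infty.
\]
Finally $\p_s|IX|\le|Z[X]|+|Ir|$. Integrate from $s_0$ and use Cauchy-Schwarz.
\end{proof}

\subsection{Solving for the profile}

\begin{lem}\label{profile}
Let $X$ be smooth on $[0,\infty)\times[0,U]$, and let $r=\p_sX-\F_q(X)$. Suppose that all derivatives of $X$ and of $e^{s/2}r$ are tame. Then $\p_sX_\infty=\F_q(X_\infty)$ has a smooth solution, defined for large $s$, such that all derivatives of $e^{s/2}(X_\infty-X)$ are tame. Any solution that approaches $X$ exponentially fast in $L^2$ equals $X_\infty$ for large $s$.
\end{lem}
\begin{proof}
Write the linearization of $\F_q$ at $X(s)$ as $w\mapsto-b[X]\cdot w+\mathcal Kw$. With $\psi=IX$, the variation of $Y[X]$ is $\dot Y=I(M_{Iw}X+M_\psi w)$. By \eqref{volt},
\begin{align*}
\norm{\dot Y}_\gamma&\lesssim\gamma^{-1}\big(\gamma^{-1/2}\norm X+\norm\psi_{L^\infty}\big)\norm w_\gamma,\\
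\norm{\mathcal Kw}_\gamma&\lesssim\big(\gamma^{-1/2}\norm X+\norm\psi_{L^\infty}\big)\norm{\dot Y}_\gamma+\gamma^{-1}\norm{Y[X]}_{L^\infty}\norm w_\gamma.
\end{align*}
Lemma \ref{forced} applies with suitable $S$ and $\Lambda$. It shows that the operator norm of $\mathcal K$ for $\norm\cdot_\gamma$ is at most $C\gamma^{-2}(1+s)+\gamma^{-1}o(s)$.

Let $\mathcal U(s,s')$ be the propagator of the linearized equation from time $s'$ back to time $s\le s'$. Take $\gamma=\epsilon s'$. Since $b[X]\cdot{}$ is skew, Gronwall's inequality bounds $\mathcal U(s,s')$ on $L^2$ by $\exp(\epsilon Us'+o(s'))$. Therefore
\[
\norm{\mathcal U(s,s')}\le C_\epsilon e^{\epsilon s'}\qquad(s\le s')\quad\text{for every }\epsilon>0.
\]

Let $\mathcal Q(w)$ be the part of $\F_q(X+w)$ of order at least two in $w$. For exponentially decaying $w$, the sum $X+w$ is an exact solution if and only if
\[
w(s)=\int_s^\infty\mathcal U(s,s')\big(r-\mathcal Q(w)\big)(s')\,ds'.
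\]
Fix $0<\beta<\frac12$. On the set where $\norm{w(s)}\le e^{-\beta s}$ for $s\ge s_0$, the map $\mathcal Q$ has Lipschitz constant $O(s^{1/2}e^{-\beta s})$ at time $s$. So the right side is a contraction of this set when $s_0$ is large. Small values of $\beta$ give the uniqueness statement. Then the fixed point does not depend on $\beta$, and $e^{s/2}\norm w$ is tame.

Suppose that $e^{s/2}\norm{w}_{H^k}$ is tame, and let $X_\infty=X+w$. Then
\[
\p_sw+b[X_\infty]\cdot w=-(b[X_\infty]-b[X])\cdot X-\tfrac12\big(M^*_{IX_\infty}Y[X_\infty]-M^*_{IX}Y[X]\big)-r.
\]
The maps $I$ and $Y[\,\cdot\,]$ gain one derivative, and $b[\,\cdot\,]$ gains two. So $e^{s/2}$ times the right side is tame in $H^{k+1}$, and $b[X_\infty]$ is tame in $C^{k+1}$. The integrating factor of $\p_s+b[X_\infty]\cdot{}$ is orthogonal. By differentiating its ODE in $u$, we see that it is tame in $C^{k+1}$. Integration from $s=\infty$ now shows that $e^{s/2}\norm w_{H^{k+1}}$ is tame. Derivatives in $s$ are read off from the equation.
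\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Call $(U,z_0)$ \emph{regular} if all derivatives of $\psi$, $Y$ and $b$ are tame on $[0,U]\times J$ for some bounded open interval $J\ni z_0$. By \eqref{bdry}, the tangential derivatives on $u=0$ are always tame, and we count $(0,z_0)$ as regular. Let $\Sigma_U$ be the set of $z_0$ for which $(U,z_0)$ is not regular. It is closed.

At a regular point, \eqref{res} and \eqref{bdry} show that Lemma \ref{profile} applies, and that all derivatives of $e^{s/2}(\psi-IX)$ and $e^{s/2}(b-b[X])$ are tame. This yields the three conclusions of Theorem \ref{main}. It remains to prove that $\Sigma_U$ has measure zero.

\subsection{The three estimates}
Fix $U$ and $z_0$, and use the norms of Section \ref{spaces}. The letter $T$ denotes a subinterval of $[0,S]$ of length at most one. Set
\begin{align*}
m(S)=1&+\sup_{s\le S}\Big(\norm{X}_{L^2(K_U)}^2+\norm{Y}_{L^2(K_U)}^2+\sup_{u\le U}|\psi|_2^2\Big)\\
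&+\sup_{T}\,\sup_{u\le U}\int_T\big(|Y|_2^2+|Z|_2^2\big)\,ds.
\end{align*}

\begin{lem}\label{A}
For almost every $z_0$,
\begin{equation}\label{EA}
\liminf_{S\to\infty}m(S)/S<\infty.
\end{equation}
\end{lem}

The second estimate carries the decay of angular derivatives across a strip of width $\ell$ in $u$. For a positive function $\omega(s)$ write $\omega(T)=\sup_T\omega$. Let $\omega_0(s)=e^{-s/6}$, and define
\begin{align*}
N(u)=1&+\norm{\p_yX|_{s=0}}_{L^2(K_U)}\\
&+\sup_T\frac{1}{\omega_0(T)}\Big(\norm{\p_yY}_{L^2_sL^2_y}+\ell^{-1/2}\norm{\p_y\psi}_{L^\infty_sL^2_y}+\ell^{-1}\norm{\p_yb}_{L^2_sL^2_y}\Big).
\end{align*}
The last three norms are taken over $s\in T$ at the given value of $u$.

\begin{lem}\label{B}
There are $\delta>0$ and $C_0\ge2$, depending only on $G$ and $V$, with the following property. If $0<\ell\le\delta/m(S)$ and $0\le u_0\le U-\ell$, then
\begin{equation}\label{EB}
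N(u_0+\ell)+\sup_{s\le S}e^{s/6}\Big(\int_{u_0}^{u_0+\ell}|\p_yX|_2^2\,du\Big)^{1/2}\le C_0N(u_0).
\end{equation}
\end{lem}

The point is that \eqref{EB} is linear, although $N(u_0)$ may be arbitrarily large. The third estimate is a regularity criterion.

\begin{lem}\label{C}
Given $\Lambda$, there is $S_0$ such that $(U,z_0)$ is regular whenever, for some $S\ge S_0$,
\begin{equation}\label{EC}
\norm{X(S)}_{L^2(K_U)}^2+\norm{Y(S)}^2_{L^2(K_U)}\le\Lambda S,\qquad \norm{\p_yX(S)}_{L^2(K_U)}\le e^{-S/10}.
\end{equation}
The time $S_0$ depends only on $\Lambda$, on $U$, and on bounds for $|Q|$ and for the constants in \eqref{bdry} on $|z-z_0|\le U+2$.
\end{lem}

We first deduce the theorem. Let $z_0$ satisfy \eqref{EA}, so that $m(S)\le\Lambda S$ along a sequence $S\to\infty$. Put
\[
\Delta=\frac{\delta}{20\Lambda\log C_0}.
\]
Suppose that $0\le U_1<U$ and $(U_1,z_0)$ is regular. We claim that $(U_2,z_0)$ is regular, where $U_2=\min(U_1+\Delta,U)$.

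For $S$ in the sequence, divide $[U_1,U_2]$ into $n=\lceil\Lambda S\Delta/\delta\rceil$ equal strips. Their width satisfies $\ell\le\delta/m(S)$ and $\ell^{-1}=O(S)$. Since $\p_y=\kappa\p_z$ and $(U_1,z_0)$ is regular, the $y$-derivatives of $X,Y,\psi,b$ are $O(e^{-s/6})$ on $K_U\cap\{u\le U_1\}$. (If $U_1=0$, only $Y,\psi,b$ are needed.) Thus $N(U_1)=O(S)$. Apply \eqref{EB} $n$ times, and note that $C_0^n\le C_0e^{S/20}$. This gives
\[
\norm{\p_yX(S)}_{L^2(K_{U_2})}\lesssim S^2e^{S/20-S/6},
\]
which is less than $e^{-S/10}$ for large $S$. Lemma \ref{C}, with $U_2$ in place of $U$, proves the claim. Starting from $U_1=0$, we reach $U$ in finitely many steps. So $z_0\notin\Sigma_U$, and Lemma \ref{A} shows that $\Sigma_U$ is null.

\subsubsection{Local energy: Proof of estimate \eqref{EA}}
Let $\mathcal E(S,z_0)=\sup_{s\le S}\norm{X(s)}^2_{L^2(K_U)}$ and
\[
\mu_S(z)=\int_0^U|X(S,u,z)|^2du+\frac12\int_0^S|Y(s,U,z)|^2ds.
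\]
Apply Lemma \ref{flux} to \eqref{I1} with $\varrho=d+(U+1-u)\kappa$, and integrate over $[0,S]\times[0,U]$. Since $Y$ is locally bounded in $z$ on $u=0$, uniformly in $s$, we get
\begin{equation}\label{mass}
\int_{|z|\le d}\mu_S\,dz\le C_d(1+S)\qquad\text{for every }d>0.
\end{equation}

Now let $s_0\le S$. Apply the second case of Lemma \ref{flux} with $\varrho=\kappa(s_0)(U+3+u)-\kappa(s)$, and integrate over $[s_0,S]\times[0,U]$. The flux through $u=0$ has a favorable sign, and we obtain
\[
\norm{X(s_0)}_{L^2(K_U)}^2\le\frac1{\kappa(s_0)}\int_{|z-z_0|\le(2U+3)\kappa(s_0)}\mu_S\,dz.
\]
So for $z_0$ in a bounded interval $J$, $\mathcal E(S,z_0)$ is controlled by the Hardy-Littlewood maximal function of the restriction of $\mu_S$ to a larger bounded interval. By \eqref{mass} and the weak type $(1,1)$ inequality,
\[
|\{z_0\in J:\ \mathcal E(S,z_0)>\Lambda S\}|\le C/\Lambda\qquad(S\ge1,\ \Lambda>0).
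\]
Fatou's lemma along integer $S$ gives $\liminf\mathcal E(S,z_0)/S<\infty$ for almost every $z_0$.

It remains to check that $m(S)\lesssim1+\mathcal E(S,z_0)$, uniformly in $S$. The bound for $\psi$ follows from $\p_u\psi=X$ and \eqref{bdry}. Since $dy=\kappa^{-1}dz$, Lemma \ref{flux} turns \eqref{I1} and \eqref{I2} into
\begin{align}
\p_s|X|_2^2+\tfrac12\p_u|Y|_2^2&\le\tfrac12|X|_2^2,\label{l1}\\
\tfrac12\p_s\big(e^{-u}|Y|_2^2\big)+\p_u\big(e^{-u}|Z|_2^2\big)&\le|X|_2^2+|Y|_2^2.\label{l2}
\end{align}
Integrating \eqref{l1} over $T\times[0,u]$ gives $\int_T|Y|_2^2ds\lesssim1+\mathcal E$. Consequently there is a time $s_0\le\inf T$, within distance one of $T$, at which $\norm{Y}_{L^2(K_U)}^2\lesssim1+\mathcal E$. If $\inf T\le1$, we simply take $s_0=0$. Integrating \eqref{l2} over $[s_0,s]\times[0,u]$, for $s\in T$, bounds the remaining terms in $m(S)$. \qed

\subsubsection{Angular derivatives: Proof of estimate \eqref{EB}}
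Write $m=m(S)$ and $N=N(u_0)$. All norms in $u$ are over $[u_0,u_0+\ell]$, and implicit constants depend only on $G$ and $V$. We assume $\delta\le1$.

We shall differentiate \eqref{XY} in two ways. The covariant derivative $D_y$ obeys a good estimate at any size, but it does not decay. The derivative $\p_y$ decays, but its estimate closes only below a threshold. The two are comparable above the threshold $m^{3/2}$, and we switch from one to the other there.

\smallskip
\emph{Step 1: a linear estimate.} Either derivative $(X',Y')$ of $(X,Y)$ solves \eqref{lin} with $f$ replaced by $f-X'$, for sources $f,g$ given below. The damping term comes from the factor $\kappa$. By Lemma \ref{flux},
\begin{equation}\label{damp}
\p_s|X'|_2^2+\tfrac12|X'|_2^2+\tfrac12\p_u|Y'|_2^2\le|X'|_2|f|_2+|Y'|_2|g|_2.
\end{equation}
Let $\omega>0$ be nonincreasing, with $e^{s/6}\omega$ nondecreasing. On $[s_0,S]$ define
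\[
[X',Y']_\omega=\sup_{T\subset[s_0,S]}\frac{1}{\omega(T)}\Big(\norm{X'}_{L^\infty_sL^2_uL^2_y}+\norm{Y'}_{L^\infty_uL^2_sL^2_y}\Big).
\]
Here and below, norms in $s$ are over $T$, and $L^2$ without subscripts refers to all three variables. We claim that
\begin{equation}\label{LE}
[X',Y']_\omega\lesssim\frac{\norm{X'(s_0)}_{L^2_{u,y}}}{\omega(s_0)}+\sup_T\frac{\norm{Y'(u_0)}_{L^2_{s,y}}+\norm f_{L^1_sL^2_{u,y}}+\ell^{1/2}\norm g_{L^2}}{\omega(T)}.
\end{equation}
Call the right side $\mathcal D$. Multiply \eqref{damp} by $e^{s/2}$, integrate over $[s_0,s]\times[u_0,u]$, and split the time integral into unit intervals. We have $\norm{Y'}_{L^2}\le\ell^{1/2}\norm{Y'}_{L^\infty_uL^2_{s,y}}$, and
\[
e^{-(s-s')/2}\omega(s')^2\le e^{-(s-s')/6}\omega(s)^2\qquad(s'\le s).
\]
Summing over the intervals gives $[X',Y']_\omega^2\lesssim\mathcal D^2+\mathcal D\,[X',Y']_\omega$, which proves \eqref{LE}.

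\smallskip
\emph{Step 2: the covariant derivative.} Since $|a|_2^2\le m$, \eqref{sob} gives $|a\cdot w|_2\lesssim m|w|_2+\min(|\p_yw|_2,|D_yw|_2)$. Therefore
\begin{equation}\label{equiv}
|D_yw|_2+m|w|_2\simeq|\p_yw|_2+m|w|_2.
\end{equation}
Take $(X',Y')=(D_yX,D_yY)$, $s_0=0$ and $\omega=m^{3/2}+N\omega_0$. By \eqref{equiv}, the two data terms in \eqref{LE} are $O(1)$. By \eqref{comm},
\[
f=2\alpha\cdot X-B_{D_y\Phi}Y,\qquad g=\ab\cdot Y+B_{D_y\Phi}X.
\]
So $|f|\lesssim|Z||X|+|Y|^2$ and $|g|\lesssim|X||Y|$.

Let $\nu=1+[X',Y']_\omega$, which is finite because the solution is smooth. Fix $T$ and put $\Gamma=\nu\,\omega(T)\ge m^{3/2}$. By \eqref{sob},
\begin{equation}\label{infty}
\norm X^2_{L^\infty_sL^2_uL^\infty_y}+\norm Y^2_{L^\infty_uL^2_sL^\infty_y}\lesssim m^{1/2}\Gamma.
\end{equation}
Since $|\Phi|_2^2\le m$, it follows that
\[
\norm{B_\Phi X}_{L^\infty_sL^2_{u,y}}+\norm{B_\Phi\tilde Y}_{L^\infty_uL^2_{s,y}}\lesssim m^{3/4}\Gamma^{1/2}\le\Gamma.
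\]
Then \eqref{XY} and \eqref{ZY} give $\norm{\p_uY}_{L^2}\lesssim\Gamma$ and $\norm{\p_uZ}_{L^2}\lesssim\ell^{1/2}\Gamma+m^{1/2}$. Moreover $\norm Y_{L^2}^2+\norm Z_{L^2}^2\le\ell m\le1$. So by \eqref{trace},
\begin{equation}\label{tr2}
\norm Y^2_{L^2_sL^\infty_uL^2_y}\lesssim\Gamma,\qquad \norm Z^2_{L^2_sL^\infty_uL^2_y}\lesssim m+\ell m^{1/2}\Gamma.
\end{equation}
H\"older's inequality, \eqref{infty} and \eqref{tr2} now yield
\begin{gather*}
\big\||Z||X|\big\|_{L^2}^2\lesssim m^{3/2}\Gamma+\ell m\Gamma^2,\\
\big\||Y|^2\big\|^2_{L^1_sL^2_{u,y}}+\ell\,\big\||X||Y|\big\|_{L^2}^2\lesssim\ell m^{1/2}\Gamma^2.
\end{gather*}
Both right sides are at most $(\nu+\delta\nu^2)\omega(T)^2$. So \eqref{LE} gives $\nu^2\lesssim1+\nu+\delta\nu^2$, and $\nu\lesssim1$ if $\delta$ is small. Using \eqref{equiv} again, we conclude that
\begin{equation}\label{step2}
[\p_yX,\p_yY]_\omega\lesssim1\qquad\text{on }[0,S].
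\end{equation}

\smallskip
\emph{Step 3: the ordinary derivative.} We show that
\begin{equation}\label{step3}
[\p_yX,\p_yY]_{\omega_0}\lesssim N\qquad\text{on }[0,S].
\end{equation}
Let $s_*$ be the least $s\ge0$ with $N\omega_0(s)\le m^{3/2}$. If $s_*>0$, then $\omega\le2N\omega_0$ on $[0,s_*]$, and \eqref{step2} gives \eqref{step3} up to time $\min(s_*,S)$. So we may assume $s_*<S$ and work on $[s_*,S]$. We have
\[
\norm{\p_yX(s_*)}_{L^2_{u,y}}\lesssim N\omega_0(s_*),
\]
where for $s_*=0$ we use the definition of $N$. On $[s_*,S]$ we have $\omega\le2m^{3/2}$, so \eqref{infty} becomes
\begin{equation}\label{coef}
\norm X_{L^\infty_sL^2_uL^\infty_y}+\norm Y_{L^\infty_uL^2_sL^\infty_y}\lesssim m.
\end{equation}
Take $(X',Y')=(\p_yX,\p_yY)$. By \eqref{sys} the sources are
\[
f=-2\p_yb\cdot X-M^*_{\p_y\psi}Y,\qquad g=M_{\p_y\psi}X.
\]
Let $\nu_0=N+[X',Y']_{\omega_0}$, computed on $[s_*,S]$. Integrating $\p_u\p_y\psi=X'$ and $\p_u\p_yb=\p_yR$ from $u_0$, we get
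\begin{equation}\label{pot}
\ell^{-1/2}\norm{\p_y\psi}_{L^\infty_sL^\infty_uL^2_y}+\ell^{-1}\norm{\p_yb}_{L^2_sL^\infty_uL^2_y}\lesssim\nu_0\,\omega_0(T).
\end{equation}
By \eqref{coef} and \eqref{pot}, $\norm f_{L^2}+\ell^{1/2}\norm g_{L^2}\lesssim\ell m\nu_0\,\omega_0(T)$. So \eqref{LE} gives $\nu_0\lesssim N+\delta\nu_0$. For small $\delta$ this proves \eqref{step3}.

Given \eqref{step3}, the integration leading to \eqref{pot} works on all of $[0,S]$, with $N$ in place of $\nu_0$. Evaluating at $u=u_0+\ell$ gives \eqref{EB}. \qed

\subsubsection{Stability: Proof of Lemma \ref{C}}\label{stab}
Let $d=\kappa(S)$. For $s\ge S$ put
\[
\Omega_s=\{(u,z):\ 0\le u\le U,\ |z-z_0|\le d+(U+1-u)\kappa\}.
\]
These sets shrink with $s$, and $\Omega_S$ corresponds to $K_U$. They all contain $[0,U]\times J$, where $J=(z_0-d,z_0+d)$. Norms on $\Omega_s$ use the measure $du\,dz$. Define
\[
\N_k(s)^2=\sup_{S\le s'\le s}\norm{\p_z^kX}^2_{L^2(\Omega_{s'})}+\int_S^s\norm{\p_z^kY}_{L^2(\Omega_{s'})}^2ds'.
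\]
By \eqref{EC}, $\N_1(S)\le e^{S/4-S/10}=e^{3S/20}$. We make the bootstrap assumption
\begin{equation}\label{boot}
\N_1(s)\le e^{s/5}\qquad(S\le s\le S_1).
\end{equation}
In Steps 1 and 2 the constants do not depend on $S$ or $S_1$.

\smallskip
\emph{Step 1: bounds along each ray.} Let
\[
\eta(s)=\kappa^{1/2}\big(\norm{\p_zX}_{L^2(\Omega_s)}+\norm{\p_zY}_{L^2(\Omega_s)}\big)+(1+s)\kappa.
\]
By \eqref{boot}, $\kappa^{1/2}\N_1\le e^{-s/20}$ and $\int_S^{S_1}s^4\eta\,ds\lesssim e^{-S/30}$.

Let $s_1\in[S,S_1]$ and $(u_1,z_1)\in\Omega_{s_1}$. We assume $z_1\ge z_0$, the other case being symmetric. For $S\le s\le s_1$ and $0\le u\le u_1$, define
\[
\bar X(s,u)=\int_0^1X(s,u,z_1-\kappa y')\,dy',
\]
and define $\bar Y$ in the same way. These averages involve only points of $\Omega_s$. In this step $\norm\cdot$ is the norm of $L^2(0,u_1)$. For $z\in[z_1-\kappa,z_1]$ we have
\[
\norm{X(z)-\bar X}\le\min(\eta,e^{-s/20}),\qquad \norm{Y(z)-\bar Y}\le\eta,\qquad |q(z)-q(z_1)|\lesssim\kappa.
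\]
The averages of $\norm{\p_yX}$ and $\norm{\p_yY}$ obey the first and second of these bounds, respectively. Now $\p_s\bar X$ is the average of $\p_sX+\frac12y'\p_yX$. So \eqref{res2} gives
\begin{equation}\label{avg}
\p_s\bar X=\F_{q(z_1)}(\bar X)+r,\qquad \norm r\lesssim(1+\norm{\bar X})^2\eta.
\end{equation}
Similarly, \eqref{res1} gives $\norm{\bar Y-Y[\bar X]}\lesssim(1+\norm{\bar X})\min(\eta,e^{-s/20})$.

In particular $\norm{\bar X(S)}^2+\norm{Y[\bar X(S)]}^2\lesssim S$, by \eqref{EC}. As long as $\norm{\bar X}\le s$, we have $\int s^2\norm r\,ds\le1$ when $S_0$ is large. Lemma \ref{forced} then improves this to $\norm{\bar X}\le Cs^{1/2}$. By continuity, \eqref{fb} holds for $\bar X$ on all of $[S,s_1]$.

We conclude that on every segment $z=\mathrm{const}$ of $\Omega_s$, for $S\le s\le S_1$,
\begin{equation}\label{ray}
\norm X_{L^2_u}\lesssim s^{1/2},\qquad Y=Y^\flat+Y^\sharp,\qquad \norm{Y^\flat}_{L^\infty_u}\lesssim s^{3/4},\qquad \norm{Y^\sharp}_{L^2_u}\lesssim s\eta,
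\end{equation}
where $Y^\flat=Y[\bar X]$.

\smallskip
\emph{Step 2: the weighted energy estimate.} For $k\ge1$, the pair $(X',Y')=\p_z^k(X,Y)$ solves \eqref{lin}. By \eqref{sys} its sources are $f=f_0+f_k$ and $g=g_0+g_k$, where
\[
|f_0|\lesssim|IY'||X|+|IX'||Y|,\qquad |g_0|\lesssim|IX'||X|.
\]
The remainders $f_k,g_k$ are sums of bilinear expressions in the pairs
\begin{equation}\label{low}
\big(\p_z^k\psi|_{u=0},\ (X,Y)\big),\qquad \big(\p_z^i\psi,\ \p_z^{k-i}(X,Y)\big),\qquad \big(\p_z^ib,\ \p_z^{k-i}X\big),
\end{equation}
with $1\le i\le k-1$.

Apply Lemma \ref{flux} and integrate against $e^{-2\gamma u}du$. On each segment $z=\mathrm{const}$, estimate $f_0$ and $g_0$ by \eqref{volt} and \eqref{ray}. With $\norm\cdot_\gamma$ now taken on $\Omega_s$, we obtain
\begin{align*}
\frac d{ds}\norm{X'}_\gamma^2+\gamma\norm{Y'}_\gamma^2\le{}&C_k+C\gamma^{-1/2}s^{1/2}\norm{X'}_\gamma\norm{Y'}_\gamma+C\big(\gamma^{-1}s^{3/4}+s\eta\big)\norm{X'}_\gamma^2\\
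&+\norm{X'}_\gamma\norm{f_k}_\gamma+\norm{Y'}_\gamma\norm{g_k}_\gamma.
\end{align*}
The constant $C_k$ bounds the flux through $u=0$. On $[S,s_1]$ choose $\gamma=s_1^{7/8}$. Absorb the factors $\norm{Y'}_\gamma$ into the left side, and use $\norm{X'}_\gamma\norm{f_k}_\gamma\le s_1^{-1}\norm{X'}_\gamma^2+s_1\norm{f_k}_\gamma^2$. The exponent in Gronwall's inequality is then at most
\[
C\int_S^{s_1}\big(\gamma^{-2}s+\gamma^{-1}s^{3/4}+s\eta+s_1^{-1}\big)\,ds\lesssim s_1^{7/8}.
\]
Removing the weight costs a factor $e^{\gamma U}$. Hence
\begin{equation}\label{Nk}
\N_k(s_1)\le e^{Cs_1^{7/8}}\Big(C_k^{1/2}+\N_k(S)+\norm{(f_k,g_k)}_{L^2([S,s_1];L^2(\Omega_s))}\Big).
\end{equation}

For $k=1$ only the first pair in \eqref{low} occurs. It contributes $O(1)$, by \eqref{bdry} and \eqref{ray}. So $\N_1(s)\le Ce^{Cs^{7/8}}e^{3S/20}$, which is less than $\frac12e^{s/5}$ if $S_0$ is large. This closes \eqref{boot}. Therefore \eqref{ray} and \eqref{Nk} hold for all times, and $\N_1$ is tame.

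\smallskip
\emph{Step 3: higher derivatives.} Constants may now depend on $S$. The sections $u=\mathrm{const}$ of $\Omega_s$ have length at least $2d$, so on $\Omega_s$
\[
\norm{Iw}_{L^\infty}\lesssim\norm w_{L^2}+\norm w_{L^2}^{1/2}\norm{\p_zw}_{L^2}^{1/2}.
\]
We apply this to the first factor of the second and third pairs in \eqref{low}. In each product at most one factor involves $Y$. We find
\[
\norm{(f_k,g_k)}_{L^2([S,s];L^2)}\lesssim s^{1/2}\Big(1+\sum_{1\le i<k}\N_i(s)\Big)^2\big(1+\N_k(s)\big)^{1/2}.
\]
By \eqref{Nk} and induction, every $\N_k$ is tame.

On $[0,U]\times J$, it follows that all $z$-derivatives of $X$ are tame in $L^\infty_zL^2_u$. Integrating the last three equations of \eqref{sys} from $u=0$, we see that all $z$-derivatives of $\psi,Y,b$ are pointwise tame.

Suppose that $\p_u^i\p_z^k(\psi,Y,b)$ is tame for all $i\le n$ and all $k$. Apply $\p_u^n\p_z^k$ to the first equation of \eqref{sys}. Since $b\cdot{}$ is skew, induction on $k$ shows that $\p_s|\p_u^n\p_z^kX|$ has a tame upper bound. So $\p_u^n\p_z^kX$ is tame. The other three equations then give the hypothesis for $n+1$. Finally, derivatives in $s$ are obtained by induction from the first equation of \eqref{sys}, the integrated form of the other three, and \eqref{bdry}. Thus $(U,z_0)$ is regular. This proves Lemma \ref{C} and completes the proof of Theorem \ref{main}. \qed

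\section{Proofs of Corollary \ref{cor} and Theorem \ref{small}}\label{rest}

In this section $\norm\cdot$ is again the norm of $L^2(0,U)$.

\subsection{Proof of Corollary \ref{cor}}
By \eqref{res2}, the error $\p_sX-\F_{q(z)}(X)$ is $O(e^{-s/3})$ in $L^2$, uniformly for $z\in J$. So \eqref{c1} gives $\norm X^2\lesssim1+|Q|^2s$. The decay estimates follow, since $\Phi$ is the first component of $IX$ and $e^s\simeq t$.

For the other statements, Theorem \ref{main} allows us to replace $X$ by the exact solution $X_\infty$. We drop the subscript. Integrating \eqref{c1} in $u$ gives
\begin{equation}\label{vir}
\p_s\int_0^u(u-u')|X|^2du'=\tfrac12|q|^2u-P[X](u).
\end{equation}

Suppose $q=0$. Then $P[X](U)$ is integrable in $s$ by \eqref{vir}, and nonincreasing by \eqref{c2}. So it is $o(1/s)$. Since $\norm X$ is bounded,
\[
\norm{Y[X]}_{L^\infty}^2\le2\norm{Y[X]}\,\norm{M_\psi X}=o(s^{-1/2}),
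\]
which is the stated rate. If $\psi(s_n)$ converges uniformly, then $X(s_n)$ converges weakly in $L^2$. So $Y[X(s_n)]$ passes to the limit pointwise, and we obtain \eqref{neutral}.

For general $q$, \eqref{vir} shows that the convex functions $s^{-1}\int_0^u(u-u')|X|^2du'$ converge to $\frac12|q|^2u-P_\infty(u)$. Their derivatives converge wherever the limit is differentiable, that is, outside a countable set. So $\sigma=\frac12|q|^2-P_\infty'$, and $0\le\sigma\le\frac12|q|^2$. We also record that
\begin{equation}\label{sig}
\int_0^U\sigma\,du=\tfrac12|q|^2U-P_\infty(U).
\end{equation}
This proves the corollary. \qed

\subsection{Proof of Theorem \ref{small}}
The solution depends smoothly on $\lambda$ on compact sets, and the constants in \eqref{bdry} are $O(\lambda)$. Take $\Lambda=1$ and $S=S_0$ in Lemma \ref{C}. Then \eqref{EC} holds for small $\lambda$, so $(U,z_0)$ is regular.

We return to Section \ref{stab}, with $(u_1,z_1)=(U,z_0)$. For $k=1$, each of the three terms in parentheses in \eqref{Nk} is $O(\lambda)$. So $\N_1(s)\lesssim\lambda e^{Cs^{7/8}}$. The term $(1+s)\kappa$ in $\eta$ accounts for \eqref{bdry} and for the variation of $q$, so it may also be multiplied by $\lambda$. Hence, in \eqref{avg},
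\begin{equation}\label{sm}
\norm{X(s_1,\cdot,z_0)-\bar X(s_1)}+\int_{s_1}^\infty s^2\norm r\,ds\lesssim\lambda e^{-s_1/5}\qquad(s_1\ge S).
\end{equation}

Let $\Xi^\lambda(\tau)=\lambda^{-1}\bar X(\tau/\lambda^2)$. Since $\F_{\lambda^2q}(\lambda X)=\lambda^3\F_q(X)$,
\begin{equation}\label{slow}
\p_\tau\Xi^\lambda=\F_{q^\lambda/\lambda^2}(\Xi^\lambda)+\tilde r,\qquad \int_{\lambda^2s_1}^\infty(1+\tau)^2\norm{\tilde r}\,d\tau\lesssim e^{-s_1/5}.
\end{equation}
By \eqref{c1}, $\norm{\Xi^\lambda}^2\lesssim1+\tau$ for $\tau\ge\lambda^2S$, uniformly in $\lambda$.

For fixed $s$, $\lambda^{-1}X(s,\cdot,z_0)$ converges to the corresponding field $X^{\rm lin}(s)$ of the free wave. Integrate \eqref{slow} over $[\lambda^2s_1,\lambda^2s_2]$, use \eqref{sm}, and let $\lambda\to0$. This gives $\norm{X^{\rm lin}(s_2)-X^{\rm lin}(s_1)}\lesssim e^{-s_1/5}$ for $s_2\ge s_1$. So $X^{\rm lin}$ converges in $L^2$ to $X_+=\p_u\psi_+$, and
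\begin{equation}\label{init}
\limsup_{\lambda\to0}\norm{\Xi^\lambda(\lambda^2s_1)-X_+}\lesssim e^{-s_1/5}.
\end{equation}
By \eqref{slow}, \eqref{init} and Gronwall's inequality,
\[
\limsup_{\lambda\to0}\norm{\Xi^\lambda(\tau)-\p_u\psi_*(\tau)}\le C_\tau e^{-s_1/5}.
\]
Since $s_1$ is arbitrary, the convergence statement follows from \eqref{sm} and \eqref{bdry}.

Finally, apply \eqref{c2} to \eqref{slow} on $[\lambda^2s_1,\infty)$, use \eqref{init}, and let $s_1\to\infty$. We obtain
\[
\limsup_{\lambda\to0}\lambda^{-4}P^\lambda_\infty(U)\le\tfrac12\int_0^U\big(|R_+|^2+|a_+\cdot\Phi_+|^2\big)\,du.
\]
If \eqref{screen} holds, the right side of \eqref{sig} is therefore positive for small $\lambda>0$. \qed

\begin{remark}\label{radial}
For MKG take $(\phi,D_t\phi)=\lambda(f_0,f_1)$ at $t=1$, where $f_0,f_1$ are smooth, radial and supported in $|x|<r_0$, and $\int\Im(\bar f_0f_1)\,dx\ne0$. Take $A_k=0$, and let the electric field be the radial solution of the Gauss constraint. Then $q_*\ne0$ and $a_+=0$. The free wave with data $(f_0,f_1)$ obeys the standard bounds
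\[
|\phi|\lesssim t^{-1/2}\ip{t-|x|}^{-1/2},\qquad |\p\phi|\lesssim t^{-1/2}\ip{t-|x|}^{-3/2}.
\]
So its charge in the region $t-|x|\ge L$ is $O(1/L)$. All of its conserved charge thus reaches null infinity, and by symmetry it is spread uniformly in $\theta$. Since $d\theta=dz/(1+z^2/4)$, this means that $\int_0^\infty j(\psi_+,\p_u\psi_+)\,du=-q_*$. Hence $R_+(u)\to0$ as $u\to\infty$, and \eqref{screen} holds for large $U$.
\end{remark}

\end{document}
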